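% Claude. Autonomous unpublished manuscript
\magnification=\magstep1
\input amstex
\documentstyle{amsppt}
\define\R{\Bbb R}
\define\cov{\operatorname{cov}}
\define\non{\operatorname{non}}
\define\covM{\operatorname{cov}(\Cal M)}
\define\nonM{\operatorname{non}(\Cal M)}
\define\Coll{\operatorname{Coll}}
\pageheight{7in}

\topmatter
\title
Borel cardinal invariants and the Cohen model
\endtitle
\abstract
Every Borel cardinal invariant is at least $\covM$ or at most $\nonM$, as Hru\v s\'ak conjectured.
Adding Cohen reals is the optimal way of making any such invariant larger than $\nonM$.
\endabstract
\subjclass
03E17, 03E15, 03E40, 03E60
\endsubjclass
\endtopmatter

\document
\head {0. Introduction}\endhead

Zapletal \cite {Z1, Z2} discovered that the search for a model of an inequality $\frak x<\frak y$ between cardinal invariants
can often be confined to a single candidate. Suppose that $\frak x$ is tame and that $\frak y$ is to be made large by the forcing axiom
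for a definable proper forcing $P$. Then, granted large cardinals, it is enough to inspect the {\it iterated $P$ extension},
obtained by a countable support iteration of $P$ of length $\omega_2$ over a model of the Continuum Hypothesis.
In these theorems the smaller invariant is nearly arbitrary, but the larger one must come with a proper forcing attached.
Here I prove an optimality theorem in which the smaller invariant is $\nonM$ and the larger one is any invariant of the following
standard form \cite {Bl}.

\definition {0.1. Definition}
Let $R$ be a relation between nonempty sets $X$ and $Y$ such that every $x\in X$ is related to some $y\in Y$. Its {\it norm} is
$$\|R\|=\min\{|A|:A\subset Y,\ \forall x\in X\ \exists y\in A\ xRy\}.$$
A {\it Borel invariant} is the norm of a Borel relation between Borel subsets of Polish spaces. {\it Projective invariants} are
defined in the same way. Real parameters are allowed, and in a forcing extension the definitions of $X,Y$ and $R$ are reinterpreted.
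\enddefinition

The entries of Cicho\'n's diagram are Borel invariants, among them the covering number $\covM$ and the uniformity $\nonM$ of the meager ideal.
So are $\frak s$ and $\frak r$. The main result is a theorem of ZFC.

\proclaim {0.2. Theorem}
For every Borel invariant $\frak y$ exactly one of the following is true:
\roster
\item $\covM\leq\frak y$ holds in $V$ and in all its forcing extensions
\item $\frak y\leq\nonM$ holds in $V$ and in all its forcing extensions.
\endroster
\endproclaim

Thus if $\nonM<\frak y$ can be forced by any means, it holds in the iterated Cohen extension. Conversely, a computation showing
that $\frak y=\aleph_1$ in that one model yields the inequality $\frak y\leq\nonM$ in all extensions. No Borel invariant
can satisfy $\nonM<\frak y<\covM$.

The theorem confirms a conjecture of Hru\v s\'ak \cite {Hr}, whose Category Dichotomy settles the case of the invariants $\cov^*(\Cal I)$
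for tall Borel ideals $\Cal I$ on $\omega$. Guzm\'an, Hru\v s\'ak and Zapletal verified the conjecture for a large class of
definable invariants and refuted its analog for Borel relations on $\omega_1^\omega$; see \cite {G}. I know of no earlier proof of the
general case. Truth in all extensions cannot be replaced by provability in ZFC, for the trivial reason that an invariant may be
defined by cases according to the truth of an undecidable arithmetic sentence.

Behind Theorem 0.2 is a minimax theorem for Baire category.

\proclaim {0.3. Theorem}
Let $X,Y$ be nonempty analytic subsets of Polish spaces and let $R$ be a Borel relation between these spaces. Exactly one of the following is true:
\roster
\item there is a continuous $f:\omega^\omega\to X$ such that $\{u:f(u)Ry\}$ is meager for every $y\in Y$
\item there is a continuous $g:\omega^\omega\to Y$ such that $\{v:xRg(v)\}$ is nonmeager for every $x\in X$.
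\endroster
\endproclaim

In other words, if every Cohen name for a point of $X$ is caught by some point of $Y$, then a single Cohen name for a point of $Y$ catches
all points of $X$. The theorem is proved in Section 1. In Section 2 I derive from it Theorem 0.2, a duality theorem for $\sigma$-ideals, and
a preservation theorem which needs neither definability nor properness of the forcing.

The relations allowed in \cite {Z2} are projective. For these the dichotomy survives with a small error term, as I show in Section 3.

\proclaim {0.4. Theorem}
Assume that there is a proper class of Woodin cardinals. For every projective invariant $\frak y$, either $\covM\leq\frak y$ holds in $V$ and
all its forcing extensions, or $V$ and all its forcing extensions satisfy $\exists n\in\omega\ \frak y\leq\max(\nonM,\aleph_n)$.
\endproclaim

Section 4 shows that the error term cannot be dropped. It also shows that Theorem 0.3, like Borel determinacy, is not provable in
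Zermelo set theory with choice. This explains why very large posets appear in the proof of a statement about Cohen reals.

Two ideas are borrowed. The count of types in Section 1 is a version of the observation, going back to Stern \cite {St}, that only set many Borel sets
of a fixed rank can be described in the ground model by forcing; see also \cite {Hj, LZ}. The ultraproduct of Vop\v enka algebras in Section 3
is a tool from Woodin's theory of models of determinacy; see \cite {CK}.

The mark (LC) on a statement means that a proper class of Woodin cardinals is assumed. The following five known results are needed only for Theorem 0.4.

\proclaim {0.5. Fact}
(Martin, Steel, Woodin; see \cite {J, L}) (LC) The Axiom of Determinacy holds in $L(\R)$, and projective statements with real parameters are absolute
between $V$ and its forcing extensions.
\endproclaim

\noindent In particular, projective sets have the Baire property, and $\omega_1$ is strongly inaccessible in $L[T]$ for every set of ordinals $T\in L(\R)$.

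\proclaim {0.6. Fact}
(Moschovakis \cite {M}, Harrington and Kechris \cite {HK}) (LC) Projective relations have projective uniformizations. For finitely many given
projective sets there is a set of ordinals $T\in L(\R)$ such that each of them is the projection of a tree in $L[T]$,
and the relation $\{\langle y,z\rangle\in\R^2:y\in L[T,z]\}$ is projective.
\endproclaim

\noindent Here $T$ codes the real parameters and the tree of a $\Pi^1_m$ scale on a complete $\Pi^1_m$ set, for a large odd number $m$.

\proclaim {0.7. Fact}
(Martin) (LC) Every set of Turing degrees in $L(\R)$ contains a cone or is disjoint from one. Given a partition of the reals into countably many
sets in $L(\R)$, one piece contains all branches of a pointed tree, that is, of a perfect binary tree computable from each of its branches.
\endproclaim

\proclaim {0.8. Fact}
(Vop\v enka; see \cite {J}) Let $M$ be an inner model of ZFC, $T\in M$ a set of ordinals, and $K$ the class of sets hereditarily definable in $M$
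from $T$ and ordinals. There are a poset $P\in K$ whose domain is an infinite ordinal below $((2^{\frak c})^+)^M$, a $P$-name $\dot x\in K$, and
a map sending each real $x\in M$ to a $K$-generic filter $G(x)\subset P$ with $\dot x/G(x)=x$. These objects, and a wellordering of $K$, are uniformly
definable in $M$ from $T$.
\endproclaim

\proclaim {0.9. Fact}
(Jackson; see \cite {Ja}) (LC) Below each projective ordinal there are only finitely many regular cardinals of $L(\R)$. Consequently, every projective
prewellordering has length less than $\aleph_\omega$.
\endproclaim

For forcing I follow \cite {J}, and for descriptive set theory \cite {K}. Reals are elements of $\R=\omega^\omega$, and $[s]$ is the basic open set given by
$s\in\omega^{<\omega}$. The sections of a relation are $R^y=\{x:xRy\}$ and $R_x=\{y:xRy\}$. The poset $\Coll(\omega,\kappa)$ is $\kappa^{<\omega}$
ordered by reverse inclusion.

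\head {1. The minimax theorem}\endhead

This section proves Theorem 0.3. The two alternatives exclude each other: by the Kuratowski--Ulam theorem, the Borel set
$\{\langle u,v\rangle:f(u)Rg(v)\}$ would be meager by (1) and nonmeager by (2). It remains to show that one of them holds.
The sets $X$ and $Y$ are continuous images of $\R$, so after pulling the relation back I may assume that $X=Y=\R$.

It is convenient to start the Borel hierarchy at zero. The $\boldsymbol\Pi^0_0$ sets are the sets $[t]$. For $\alpha>0$, a $\boldsymbol\Pi^0_\alpha$ set is the
complement of a countable union of sets from $\bigcup_{\beta<\alpha}\boldsymbol\Pi^0_\beta$; these are the usual classes. Category and forcing obey the same
recursion along this hierarchy. If $B$ is the complement of $\bigcup_nB_n$ with all $B_n$ Borel, then
\roster
\item"{$(*)$}" $B$ is comeager in $[s]$ if and only if no $B_n$ is comeager in any $[s']$ with $s'\supset s$
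\item"{$(**)$}" $p\Vdash\dot x\in B$ if and only if no $q\leq p$ forces $\dot x$ into any single $B_n$.
\endroster

A {\it code} is a function $c:\omega^{<\omega}\to\omega$. It defines a continuous function $f_c:\R\to\R$ by $f_c(u)(k)=c(u\restriction k+1)$.
I will prove that one of the following holds:
\roster
\item"{(A)}" there is a code $c$ such that $f_c^{-1}R^y$ is meager for every real $y$
\item"{(B)}" there is a code $c$ such that $f_c^{-1}R_x$ is nonmeager for every real $x$.
\endroster
Applying $(*)$ along a Borel definition of $R$ produces Borel definitions of the sets $\{\langle c,y\rangle:f_c^{-1}R^y$ is meager$\}$ and
$\{\langle c,x\rangle:f_c^{-1}R_x$ is meager$\}$, and these definitions are valid in every outer model. So being a witness to (A) or to (B) is a
$\boldsymbol\Pi^1_1$ property of $c$. The statements (A) and (B) are $\boldsymbol\Sigma^1_2$, and by Shoenfield's theorem it is enough to
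verify one of them in some forcing extension.

Codes are obtained from names in countable posets.

\proclaim {1.1. Lemma}
Let $P$ be a countable poset, $p\in P$, and $\dot x$ a $P$-name for a real. There is a code $c$ such that for every Borel set $B$, the set
$f_c^{-1}B$ is meager if and only if $p\Vdash\dot x\notin B$.
\endproclaim

\demo {Proof}
Choose conditions $p_s$ for $s\in\omega^{<\omega}$ as follows. Put $p_\emptyset=p$. Let $p_{s^\smallfrown n}$, $n\in\omega$, list all conditions below $p_s$
which decide $\dot x(|s|)$, with repetitions allowed, and let $c(s^\smallfrown n)$ be the decided value. The value $c(\emptyset)$ is irrelevant. Note that for
every $q\leq p_s$ there is $s'\supset s$ with $p_{s'}\leq q$.

I claim that $f_c^{-1}B$ is comeager in $[s]$ if and only if $p_s\Vdash\dot x\in B$. First let $B=[t]$. If $p_s\Vdash t\subset\dot x$, then $f_c$ maps $[s]$ into $[t]$.
Otherwise there are $s'\supset s$ and $k<|t|$ with $p_{s'}\Vdash\dot x(k)\neq t(k)$, and $f_c$ maps $[s']$ into the complement of $[t]$. The induction step
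follows from $(*)$, $(**)$ and the last sentence of the previous paragraph. The lemma is the claim for $s=\emptyset$ and the complement of $B$. \qed
\enddemo

For later use, note that if $u$ is a Cohen real over a model in which this construction was performed, then the conditions $p_{u\restriction k}$ generate
a filter generic over that model, and this filter evaluates $\dot x$ as $f_c(u)$.

Every poset becomes countable in some extension, so all names in all posets are potential sources of witnesses. They form a proper class. However,
Borel sets of a fixed rank can distinguish only set many of them, even if the Borel sets are taken from arbitrary extensions.

\definition {1.2. Definition}
Let $P$ be a poset and $\dot x$ a $P$-name for a real. For $p\in P$ and $\alpha\in\omega_1$ define the {\it $\alpha$-type} of the triple $\langle P,\dot x,p\rangle$ by
$$\align
\tau_0(P,\dot x,p)&=\{t\in\omega^{<\omega}:p\Vdash t\subset\dot x\},\\
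\tau_\alpha(P,\dot x,p)&=\{\langle\beta,\tau_\beta(P,\dot x,q)\rangle:\beta<\alpha,\ q\leq p\}\quad\text{for }\alpha>0.
\endalign$$
\enddefinition

Every $\alpha$-type belongs to the set $Z_\alpha$, where $Z_0=\Cal P(\omega^{<\omega})$ and $Z_\alpha=\Cal P(\bigcup_{\beta<\alpha}\{\beta\}\times Z_\beta)$.
This set does not depend on the poset.

\proclaim {1.3. Lemma}
Suppose that $\langle P,\dot x,p\rangle$ and $\langle P',\dot x',p'\rangle$ are triples in $V$ with the same $\alpha$-type, and $W$ is a forcing extension of $V$.
Then in $W$, for every $\boldsymbol\Pi^0_\alpha$ set $B$, $p\Vdash_P\dot x\in B$ if and only if $p'\Vdash_{P'}\dot x'\in B$.
\endproclaim

\demo {Proof}
Argue by induction on $\alpha$. The relation $p\Vdash t\subset\dot x$ is absolute between $V$ and $W$, and this settles the case $\alpha=0$.
Let $\alpha>0$, work in $W$, and let $B$ be the complement of $\bigcup_nB_n$, where the sets $B_n$ have smaller rank. Suppose that $p$ does not force $\dot x\in B$.
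By $(**)$ there are $q\leq p$ and $n$ such that $q\Vdash\dot x\in B_n$. Say $B_n$ is $\boldsymbol\Pi^0_\beta$ with $\beta<\alpha$. As the $\alpha$-types agree, there is
$q'\leq p'$ with $\tau_\beta(P',\dot x',q')=\tau_\beta(P,\dot x,q)$. By the induction hypothesis $q'\Vdash\dot x'\in B_n$, so $p'$ does not force $\dot x'\in B$.
The converse is symmetric. \qed
\enddemo

The point of the next lemma is that the cardinal $\kappa$ is chosen before the poset $P$.

\proclaim {1.4. Lemma}
Suppose that (A) fails. There is an infinite cardinal $\kappa$ such that for every poset $P$ and all mutually generic filters $G\subset P$ and
$H\subset\Coll(\omega,\kappa)$, for every real $x\in V[G]$ there is a real $y\in V[H]$ with $xRy$.
\endproclaim

\demo {Proof}
Fix $0<\alpha<\omega_1$ such that the complement of $R$ is $\boldsymbol\Pi^0_\alpha$. For each $i\in Z_\alpha$ which is the $\alpha$-type of some triple, choose one such triple
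$\langle P_i,\dot x_i,p_i\rangle$. Let $\kappa$ be an infinite cardinal at least as large as all the posets $P_i$.

Suppose that $P,G,H$ and $x=\dot x/G$ form a counterexample, where $\dot x\in V$ is a $P$-name for a real. The filter $G$ is generic over $V[H]$, so some condition $p\in G$
forces over $V[H]$ that $\dot x$ is related to no real of $V[H]$. The triple $\langle P,\dot x,p\rangle$ is in $V$. Let $i$ be its $\alpha$-type.

Now work in $V[H]$. For every real $y$ we have $p\Vdash\dot x\notin R^y$, and so $p_i\Vdash\dot x_i\notin R^y$ by Lemma 1.3. The poset $P_i$ is countable here.
Lemma 1.1 therefore gives a code $c$ such that $f_c^{-1}R^y$ is meager for every real $y$. Thus (A) holds in $V[H]$, and hence in $V$, a contradiction. \qed
\enddemo

To finish the proof of Theorem 0.3, suppose that (A) fails, take $\kappa$ from Lemma 1.4, and write $Q=\Coll(\omega,\kappa)$. In $V$ fix a set $N$ of at most $2^\kappa$ many
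$Q$-names for reals such that every real in a $Q$-extension of $V$ is the value of a name in $N$. Let $G\subset\Coll(\omega,2^\kappa)$ be generic and work in $V[G]$.

Both $Q$ and $N$ are now countable; write $N=\{\dot y_n:n\in\omega\}$. Let $Q^*$ consist of a largest element $1$ and, below it, pairwise incompatible copies $Q_n$, $n\in\omega$,
of $Q$. Let $\dot y$ be the $Q^*$-name which agrees with $\dot y_n$ on $Q_n$. Let $c$ be the code which Lemma 1.1 assigns to $Q^*$, $1$ and $\dot y$.

Let $x\in V[G]$ be any real. A filter $H\subset Q$ generic over $V[G]$ is mutually generic with $G$, so Lemma 1.4 shows that $Q\Vdash\exists n\ \check xR\dot y_n$.
In particular, $Q^*$ does not force $\dot y\notin R_x$, and so $f_c^{-1}R_x$ is nonmeager. Thus (B) holds in $V[G]$, and hence in $V$. Theorem 0.3 follows.

\head {2. The cardinal invariants}\endhead

\demo {Proof of Theorem 0.2}
Let $\frak y=\|R\|$. Continuous maps of $\R$ onto the Borel sets $X$ and $Y$ remain onto in all extensions by Shoenfield's theorem, and pulling $R$ back along them does not change
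the norm. So assume that $X=Y=\R$. By Section 1 there is a code $c$ witnessing (A) or (B), and it remains a witness in every extension. Work in any of these models.

Suppose that $c$ witnesses (A). If $A$ is a set as in Definition 0.1, then the meager sets $f_c^{-1}R^y$, $y\in A$, cover $\R$. Therefore $\covM\leq\|R\|$.

Suppose that $c$ witnesses (B). Choose a set $Z\subset\R$ of size $\nonM$ which is nonmeager in every $[s]$. It meets every nonmeager Borel set, and in particular
every set $f_c^{-1}R_x$. So the image of $Z$ under $f_c$ shows that $\|R\|\leq\nonM$.

The two alternatives of the theorem are incompatible because $\nonM<\covM$ can be forced. \qed
\enddemo

The iterated Cohen extension satisfies $\nonM=\aleph_1$ and $\covM=\frak c=\aleph_2$ \cite {BJ}. The optimality theorem is now immediate.

\proclaim {2.1. Corollary}
The following are equivalent for every Borel invariant $\frak y$:
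\roster
\item $\nonM<\frak y$ holds in some forcing extension
\item $\nonM<\frak y$ holds in the iterated Cohen extension
\item $\covM\leq\frak y$ holds in every forcing extension.
\endroster
\endproclaim

There is a parallel statement about preservation. Say that an outer model $W$ of $V$ {\it preserves} $R$ if every point of $X$ in $W$ is related to a point
of $Y$ in $V$. Familiar instances are adding no dominating reals, no random reals, or no unsplit reals.

\proclaim {2.2. Corollary}
Suppose that $R$ is a Borel relation as in Definition 0.1, and the extensions by one Cohen real preserve $R$. Then so does every outer model in which the set
$\R\cap V$ is nonmeager.
\endproclaim

\demo {Proof}
Again let $X=Y=\R$. If $c$ witnessed (A) and $u$ were a Cohen real, then $f_c(u)$ would be related to no real of $V$. So some code $c\in V$ witnesses (B), and it does so in
the outer model as well. There the set $\R\cap V$ is nonmeager in every $[s]$, since the natural homeomorphism of $\R$ with $[s]$ maps it onto $[s]\cap V$.
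So for every real $x$ there is $v\in\R\cap V$ with $xRf_c(v)$, and $f_c(v)\in V$. \qed
\enddemo

Thus a forcing which keeps the ground model reals nonmeager has every preservation property of this form that Cohen forcing has. This applies to iterations
of any length and support, whether or not the iterands are definable or proper.

Call a $\sigma$-ideal $I$ on a Polish space $X$ {\it Borel generated} if $X\notin I$ and $I$ is $\sigma$-generated by the sections $R^y$ of a Borel set
$R\subset X\times\R$ which together cover $X$. Every such ideal is related to the meager ideal in one of two ways. The second is the way in which the null ideal
is related to it by Rothberger's theorem.

\proclaim {2.3. Corollary}
For a Borel generated $\sigma$-ideal $I$, exactly one of the following holds in all forcing extensions:
\roster
\item $\covM\leq\cov(I)$ and $\non(I)\leq\nonM$
\item $\cov(I)\leq\nonM$ and $\covM\leq\non(I)$.
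\endroster
If one of these four inequalities holds in all forcing extensions, then so does the dual inequality on the same line.
\endproclaim

\demo {Proof}
Pull the ideal back to $\R$; this changes neither invariant. As $\cov(I)=\|R\|$, the inequalities for $\cov(I)$ were derived above from (A) and (B) respectively.

Suppose that $c$ witnesses (A). All sets in $I$ have meager preimages under $f_c$, so the image of a nonmeager set is not in $I$. Hence $\non(I)\leq\nonM$.

Suppose that $c$ witnesses (B), and let $A\subset\R$ have size less than $\covM$. For each $x\in A$ choose $s_x$ such that $f_c^{-1}R_x$ is comeager in $[s_x]$.
For each $s$ choose a point $v_s\in[s]$ which belongs to $f_c^{-1}R_x$ for all $x\in A$ with $s_x=s$. Then $A\subset\bigcup_sR^{f_c(v_s)}\in I$. Hence $\covM\leq\non(I)$.

Finally, in an extension with $\nonM<\covM$, either line contradicts both inequalities of the other line. This proves the remaining assertions. \qed
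\enddemo

This is a duality theorem of the kind studied in \cite {SZ}, here without large cardinals and in both directions. The last corollary describes the ideals which have
the Fubini property with respect to category. For ideals with a proper quotient forcing, this property and its connection with the preservation of category are studied
in \cite {Z3, Chapter 3}. No properness is needed below.

\proclaim {2.4. Corollary}
The following are equivalent for a Borel generated $\sigma$-ideal $I$ on $X$:
\roster
\item whenever $D\subset X\times\R$ is Borel and all sections $D^v$ are in $I$, the set $\{x:D_x$ is nonmeager$\}$ is in $I$
\item for every analytic set $A\notin I$ there is a continuous $f:\R\to A$ under which all sets in $I$ have meager preimages.
\endroster
\endproclaim

\demo {Proof}
Assume (1) and apply Theorem 0.3 to $A$, $\R$ and $R$. A function $g$ as in its second alternative would make $D=\{\langle x,v\rangle:xRg(v)\}$ a counterexample to (1).
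So the first alternative holds, and it gives (2). Now assume (2) and let $D$ be a counterexample to (1). The set $A=\{x:D_x$ is nonmeager$\}$ is Borel \cite {K, 16.1};
take $f$ as in (2). The set $\{\langle u,v\rangle:\langle f(u),v\rangle\in D\}$ violates the Kuratowski--Ulam theorem. \qed
\enddemo

\head {3. The projective case}\endhead

This section proves Theorem 0.4, and (LC) is in force throughout. Let $\frak y=\|R\|$ with $R$ projective. Pulling $R$ back along projective surjections, assume that $X=Y=\R$.
The statement (A) is projective, so it has the same truth value in all extensions. Where it holds, it implies $\covM\leq\frak y$ just as before. The large cardinal
hypothesis persists to all extensions. So it is enough to assume that (A) fails and prove in $V$ that $\frak y\leq\max(\nonM,\aleph_n)$ for some $n$.

The sections of $R$ no longer have bounded Borel rank, and types cannot be counted. Instead I will find an inner model over which all reals are generic for one small poset.

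View each real $y$ as a sequence of reals $(y)_n$, and let $xSy$ stand for $\exists n\ xR(y)_n$. Since $\|R\|\leq\|S\|\cdot\aleph_0$, it suffices to bound $\|S\|$. Put
$$C=\{\langle c,y\rangle:f_c^{-1}S^y\text{ is comeager}\}.$$
For every code $c$ there is $y$ with $\langle c,y\rangle\in C$. To see this, note that for every $s$ the function $u\mapsto f_c(s^\smallfrown u)$ also has a code. As (A) fails, there is
$y_s$ such that $f_c^{-1}R^{y_s}$ is nonmeager in $[s]$. If $y$ lists all the reals $y_s$, then $f_c^{-1}S^y$ is nonmeager in every $[s]$, and by the Baire property it is comeager.

Fix $T$ as in Fact 0.6 for the sets $S$ and $C$, and a tree $U\in L[T]$ with $p[U]=S$. For a Turing degree $d$ let $M_d=L[T,z]$, where $z$ is any real in $d$. Let
$K_d$, $P_d$, $\dot x_d$ and $G_d(\cdot)$ be the objects which Fact 0.8 provides for $M_d$ and $T$, and let the ordinal $\lambda_d$ be the domain of $P_d$.
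These assignments are definable in $L(\R)$ from $T$. Since $\omega_1$ is inaccessible in $M_d$, all the generic objects used in the next proof exist in $V$.

\proclaim {3.1. Lemma}
In $K_d$ there is a $\Coll(\omega,\lambda_d)$-name $\dot y_d$ for a real such that the product $\Coll(\omega,\lambda_d)\times P_d$ forces $\langle\dot x_d,\dot y_d\rangle\in p[\check U]$.
\endproclaim

\demo {Proof}
Let $H\in V$ be a $K_d$-generic filter on $\Coll(\omega,\lambda_d)$. Such filters exist through every condition. So by the maximal principle it is enough to find a real $y\in K_d[H]$
such that $P_d$ forces $\langle\dot x_d,\check y\rangle\in p[\check U]$ over $K_d[H]$.

In $K_d[H]$ the poset $P_d$ is countable. Perform there the construction of Lemma 1.1, starting from the largest condition, to obtain the conditions $p_s$ and the code $c$.
The set $C$ is the projection of a tree in $K_d$ and its section at $c$ is nonempty. By the absoluteness of wellfoundedness there is $y\in K_d[H]$ with $\langle c,y\rangle\in C$.

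Suppose that some condition forces $\langle\dot x_d,\check y\rangle\notin p[\check U]$. Then some $p_s$ does. In $V$, the set $f_c^{-1}S^y$ is comeager, and so is the set of Cohen reals over $K_d[H]$.
Choose $u\in[s]$ in both sets. By the remark after Lemma 1.1, $u$ induces a $K_d[H]$-generic filter on $P_d$ which contains $p_s$ and evaluates $\dot x_d$ as $f_c(u)$.
But $\langle f_c(u),y\rangle\in p[U]$ holds in $V$, and therefore in the extension by this filter. This is a contradiction. \qed
\enddemo

From now on $\dot y_d$ is the least such name in the canonical wellordering of $K_d$. Let $K$ be the ultraproduct of the models $K_d$ by the cone filter, formed with functions in $L(\R)$.
The filter is an ultrafilter in $L(\R)$ by Fact 0.7. \L o\'s's theorem holds because the models $K_d$ are uniformly wellordered. The ultraproduct is wellfounded because
countably many cones have a common element, and I identify it with its transitive collapse. Let $\lambda$, $P$, $\dot x$, $\dot y$ and $U^*$ be the elements of $K$ represented by the
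functions sending $d$ to $\lambda_d$, $P_d$, $\dot x_d$, $\dot y_d$ and $U$ respectively. Two observations are needed.

First, $p[U^*]\subset S$. Given a branch through $U^*$ above a pair of reals, choose functions representing its countably many ordinal entries. Their values at a sufficiently
high degree form a branch through $U$ above the same pair.

Second, every real $x$ is the value of $\dot x$ under a $K$-generic filter on $P$. Let $G(x)$ consist of the conditions represented by functions $F$ with $F(d)\in G_d(x)$
on a cone. This is a filter, and it evaluates $\dot x$ as $x$. If a dense set in $K$ is represented by $d\mapsto D_d$, then $d\mapsto\min(D_d\cap G_d(x))$ represents a member
of it which lies in $G(x)$.

\proclaim {3.2. Lemma}
If $\Cal S$ is a stationary set of countably infinite subsets of $\lambda$, then $\|S\|\leq\nonM\cdot|\Cal S|$.
\endproclaim

\demo {Proof}
For $h\in\lambda^\omega$ define a real $y(h)$ as follows: $y(h)(k)$ is the value of $\dot y(k)$ decided by an initial segment of $h$, or $0$ if no initial segment decides it.
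For each $\sigma\in\Cal S$ the space $\sigma^\omega$ is a copy of $\R$; choose a nonmeager set $A_\sigma\subset\sigma^\omega$ of size $\nonM$. I will show that every real $x$ is $S$-related to
$y(h)$ for some $h\in\bigcup_{\sigma\in\Cal S}A_\sigma$.

By Lemma 3.1, \L o\'s's theorem and the product forcing theorem, $\Coll(\omega,\lambda)$ forces $\langle\check x,\dot y\rangle\in p[\check U^*]$ over $K[G(x)]$.
Let $\dot b\in K[G(x)]$ be a name for a witnessing sequence of ordinals. Let $E_k\subset\lambda^{<\omega}$ be the open dense set of conditions deciding $\dot y\restriction k$ and
$\dot b\restriction k$. For club many countable sets $\sigma\subset\lambda$, all the sets $E_k\cap\sigma^{<\omega}$ are dense in $\sigma^{<\omega}$. Choose such a set $\sigma$ in $\Cal S$.
Comeager many $h\in\sigma^\omega$ have an initial segment in every $E_k$, so some $h\in A_\sigma$ does. The decisions made along $h$ form a branch of $U^*$ above
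$\langle x,y(h)\rangle$. By the first observation, $xSy(h)$. \qed
\enddemo

\proclaim {3.3. Lemma}
The ordinal $\lambda$ is less than the length of a projective prewellordering.
\endproclaim

\demo {Proof}
Let $\gamma_d=((2^{\frak c})^+)^{M_d}$, a countable ordinal greater than $\lambda_d$. I first show that there is a projective function assigning to each real $z$ a wellordering
$w(z)$ of $\omega$ of type $\gamma_d$, where $d$ is the degree of $z$.

Let $\alpha$ be a countably infinite ordinal and $a\subset\alpha$. For a bijection $e:\omega\to\alpha$ let $w_e$ be the induced wellordering of $\omega$. Then
$$a\in L[T,z]\quad\text{if and only if}\quad e^{-1}a\in L[T,z,w_e]\text{ for all bijections }e:\omega\to\alpha.$$
The implication from left to right holds as $e\in L[w_e]$. For the converse, take two bijections which are mutually generic over $L[T,z]$. The set $a$ is in both
of the resulting extensions, and so in $L[T,z]$. By Fact 0.6, the relation ``$a$ is a bounded subset of $\omega_1$ and $a\in L[T,z]$'' is therefore definable from a real parameter over
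the hereditarily countable sets. The cardinals $\frak c$, $2^{\frak c}$ and $(2^{\frak c})^+$ of $L[T,z]$ are countable ordinals, and they are successively definable
from this relation, since the relevant enumerations are coded by bounded subsets of $\omega_1$. So the relation ``$w$ is a wellordering of $\omega$ of type $\gamma_d$, where $d$ is the degree of $z$'' is
projective. Uniformize it to get $w(z)$.

Call a pair $\langle t,n\rangle$ {\it good} if $t$ is a pointed tree, $n\in\omega$, and for branches $z$ of $t$ the rank of $n$ in $w(z)$ depends only on the degree of $z$. A pointed tree has
branches of all degrees in a cone. So a good pair defines on a cone a function $F_{t,n}$ with $F_{t,n}(d)<\gamma_d$. Comparing these functions on a cone is a
projective prewellordering of the set of good pairs.

Let $F\in L(\R)$ be any function with $F(d)<\gamma_d$ for all $d$. Partition the reals $z$ according to the number which has rank $F(d)$ in $w(z)$, where $d$ is the degree of $z$.
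Fact 0.7 gives a good pair with $F_{t,n}=F$ on a cone. So the length of the prewellordering is the ordinal represented by $d\mapsto\gamma_d$, and this is greater than $\lambda$. \qed
\enddemo

By Lemma 3.3 and Fact 0.9, $|\lambda|=\aleph_n$ for some $n\in\omega$. There is a stationary subset of $[\omega_n]^{\aleph_0}$ of size at most $\aleph_n$: by induction on $n$,
take the union of such stationary subsets of $[\alpha]^{\aleph_0}$ over all infinite $\alpha<\omega_n$. Lemma 3.2 now gives $\frak y\leq\max(\nonM,\aleph_n)$, and Theorem 0.4 is proved.

\head {4. The limits of the dichotomy}\endhead

Theorem 0.2 does not extend to all the tame invariants of \cite {Z2}, whose definitions may impose an internal structure on the witnessing set. As noted in \cite {G}, the almost
disjointness number is a counterexample: $\frak a<\covM$ holds in the Cohen model, while $\nonM<\frak a$ can be forced \cite {Br}. Nor can category be replaced by measure, since
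$\frak d<\cov(\Cal N)$ in the random model and $\non(\Cal N)<\frak d$ in the Miller model \cite {BJ}. The next example shows that the error term of Theorem 0.4 is needed.

\proclaim {4.1. Proposition}
(LC) There is a projective invariant $\frak y$ such that $\nonM<\frak y<\covM$ holds in some forcing extension.
\endproclaim

\demo {Proof}
For a real $x$ let $\rho(x)$ be the cardinal successor of the true $\omega_1$ as computed in $L[x]$. Since $x^\#$ exists, $\rho(x)<\omega_2$. Let $xRy$ if $\rho(x)\leq\rho(y)$.
This can be read off $\langle x,y\rangle^\#$, so $R$ is projective. By Shelah's theorem the nonstationary ideal on $\omega_1$ can be forced to be saturated. By Woodin's theorem
\cite {W, Chapter 3}, saturation together with a measurable cardinal implies that the range of $\rho$ is cofinal in $\omega_2$. Add $\aleph_3$ Cohen reals to such a model.
Cardinals are preserved, so the range of $\rho$ is still cofinal in $\omega_2$. Hence $\nonM=\aleph_1$, $\|R\|=\aleph_2$ and $\covM\geq\aleph_3$. \qed
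\enddemo

For a relation of Borel rank $\alpha$, the proof in Section 1 used about $\alpha$ iterations of the powerset operation. To see that such iterations cannot be avoided, consider
the following diagonalization statement.
\roster
\item"{(D)}" Let $E$ be a Borel equivalence relation on $\R$. Let $F:\R^\omega\to\R$ be a Borel function such that $F(\vec z)\,E\,F(\vec z\,')$ whenever $\vec z$ and $\vec z\,'$ meet the same
$E$-classes. Then there is a sequence $\vec z$ such that $F(\vec z)$ is $E$-equivalent to one of its terms.
\endroster
Friedman \cite {F} proved (D) in ZFC and showed that it requires uncountably many iterations of the powerset operation. In particular, it is not provable in Zermelo set theory with choice.

\proclaim {4.2. Proposition}
Theorem 0.3 implies (D), provably in Zermelo set theory with choice and also in ZFC without the powerset axiom.
\endproclaim

\demo {Proof}
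Suppose that $E$ and $F$ form a counterexample to (D), and fix a real $z_*$. A {\it hierarchy} is a pair $\langle L,e\rangle$, where $L$ is a linear ordering of $\omega$ and $e:\omega\to\R$,
such that $e(a)\,E\,F(\vec z_a)$ for every $a$. Here $\vec z_a(b)=e(b)$ if $b<_La$, and $\vec z_a(b)=z_*$ otherwise. The set $X$ of hierarchies is Borel, and every wellordering of $\omega$
carries a hierarchy. In every hierarchy the reals $e(a)$ are pairwise inequivalent.

Let $x=\langle L,e\rangle$ and $y=\langle L',e'\rangle$ be hierarchies. Say that $a$ is {\it matched with} $a'$ if the relation $e(b)\,E\,e'(b')$ is an order isomorphism between
$\{b:b\leq_La\}$ and $\{b':b'\leq_{L'}a'\}$. The matched elements form initial segments of $L$ and $L'$, and the same relation is an isomorphism between these segments.
Put $x\succ y$ if $L$ has a least unmatched element. This is a Borel relation. It is asymmetric: if $a$ and $a'$ were the least unmatched elements of $L$ and $L'$, their
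predecessors would carry the same $E$-classes, so $e(a)\,E\,e'(a')$ would hold, and $a$ would be matched with $a'$.

I claim that for every continuous $h:\R\to X$ there is $x\in X$ such that $x\succ h(v)$ for comeager many $v$. For each $s\in\omega^{<\omega}$ and $a'\in\omega$ there is, up to isomorphism, at most one
wellordering which is isomorphic to the set of predecessors of $a'$ in $h(v)$ for comeager many $v\in[s]$. Choose a wellordering $L$ of $\omega$ with an element $a$ whose set
of predecessors is longer than all of these countably many wellorderings, and let $x$ be a hierarchy on $L$. For each $a'$, the set of those $v$ for which $a$ is matched with $a'$ in $h(v)$
is Borel and comeager in no $[s]$, so it is meager. Thus for comeager many $v$ the wellordering $L$ has an unmatched element, and so a least one. This proves the claim.

Apply Theorem 0.3 with $Y=X$ to the relation given by $xRy$ if $y\succ x$. The claim with $h=f$ refutes the first alternative. The claim with $h=g$, together with asymmetry,
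refutes the second. The whole argument refers only to reals, countable wellorderings and Borel codes, so it can be carried out in either theory. \qed
\enddemo

\Refs
\widestnumber\key{CK}

\ref\key BJ \by T. Bartoszy\'nski and H. Judah \book Set Theory: On the Structure of the Real Line \publ A K Peters \yr 1995 \endref

\ref\key Bl \by A. Blass \paper Combinatorial cardinal characteristics of the continuum \inbook Handbook of Set Theory \publ Springer \yr 2010 \pages 395--489 \endref

\ref\key Br \by J. Brendle \paper Mad families and iteration theory \inbook Logic and Algebra, Contemp. Math. 302 \publ Amer. Math. Soc. \yr 2002 \endref

\ref\key CK \by A. Caicedo and R. Ketchersid \paper A trichotomy theorem in natural models of AD$^+$ \inbook Set Theory and Its Applications, Contemp. Math. 533 \publ Amer. Math. Soc. \yr 2011 \endref

\ref\key F \by H. Friedman \paper On the necessary use of abstract set theory \jour Adv. Math. \vol 41 \yr 1981 \pages 209--280 \endref

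\ref\key G \by O. Guzm\'an \paper P-points, MAD families and cardinal invariants \paperinfo thesis, arXiv:1810.09680 \endref

\ref\key HK \by L. Harrington and A. S. Kechris \paper On the determinacy of games on ordinals \jour Ann. Math. Logic \vol 20 \yr 1981 \pages 109--154 \endref

\ref\key Hj \by G. Hjorth \paper An absoluteness principle for Borel sets \jour J. Symbolic Logic \vol 63 \yr 1998 \pages 663--693 \endref

\ref\key Hr \by M. Hru\v s\'ak \paper Kat\v etov order on Borel ideals \jour Arch. Math. Logic \vol 56 \yr 2017 \pages 831--847 \endref

\ref\key Ja \by S. Jackson \paper Structural consequences of AD \inbook Handbook of Set Theory \publ Springer \yr 2010 \endref

\ref\key J \by T. Jech \book Set Theory, third millennium edition \publ Springer \yr 2003 \endref

\ref\key K \by A. S. Kechris \book Classical Descriptive Set Theory \publ Springer \yr 1995 \endref

\ref\key L \by P. Larson \book The Stationary Tower \publ Amer. Math. Soc. \yr 2004 \endref

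\ref\key LZ \by P. Larson and J. Zapletal \book Geometric Set Theory \publ Amer. Math. Soc. \yr 2020 \endref

\ref\key M \by Y. N. Moschovakis \book Descriptive Set Theory, second edition \publ Amer. Math. Soc. \yr 2009 \endref

\ref\key SZ \by S. Shelah and J. Zapletal \paper Duality and the PCF theory \jour Math. Res. Lett. \vol 9 \yr 2002 \endref

\ref\key St \by J. Stern \paper On Lusin's restricted continuum problem \jour Ann. of Math. \vol 120 \yr 1984 \pages 7--37 \endref

\ref\key W \by W. H. Woodin \book The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal \publ de Gruyter \yr 1999 \endref

\ref\key Z1 \by J. Zapletal \paper Isolating cardinal invariants \jour J. Math. Log. \vol 3 \yr 2003 \pages 143--162 \endref

\ref\key Z2 \bysame \paper Countable support iteration revisited \paperinfo arXiv preprint \yr 2001 \endref

\ref\key Z3 \bysame \book Forcing Idealized \publ Cambridge University Press \yr 2008 \endref

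\endRefs
\enddocument
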